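\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Period and index on abelian varieties]
{Period and index of Brauer classes on higher-dimensional abelian varieties}
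\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 14F22; Secondary 14K05, 16K50, 58B34}

\begin{abstract}
We show that the index of a Brauer class on a complex abelian variety of
dimension $g$ divides an explicit constant times the $(g-1)$-st power of its
period. This proves the period-index conjecture for such classes in every
dimension away from finitely many primes, and for all periods prime to $g!$ in
the principally polarized case. The conjecture was known for $g\le 3$. The bound
is also carried over to algebraically closed fields whose characteristic does not
divide the period.
\end{abstract}

\maketitle

\section{Introduction} \label{introduction:sec}

Let $X$ be a smooth connected complex projective variety of dimension $g\ge 2$,
and denote by $\Br(X)$ its Brauer group. The \emph{period} $\per(\alpha)$ of a
class $\alpha\in\Br(X)$ is its order. The \emph{index} $\ind(\alpha)$ is the
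degree of the central division algebra over the function field $\C(X)$ which
represents $\alpha$. The period divides the index, and the two have the same
prime factors. The period-index conjecture, which goes back to
Colliot-Th\'el\`ene \cite{CT}, predicts that
\begin{equation} \label{conjecture:eq}
\ind(\alpha)\ \big|\ \per(\alpha)^{g-1}.
\end{equation}
Examples of Gabber in the appendix to \cite{CT} show that no smaller exponent
can work.

For surfaces, \eqref{conjecture:eq} is a theorem of de Jong \cite{dJ}. In higher
dimensions the index divides a power of the period with exponent depending only
on $X$. This was shown by de Jong and Perry \cite{dJP} under the Lefschetz
standard conjecture in degree two, and by Huybrechts and Mattei \cite{HM}
unconditionally.

Abelian varieties are a basic test case. A Brauer class on an abelian variety is
given by a rational skew-symmetric matrix, and putting this matrix in block form
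shows at once that $\ind(\alpha)$ divides $\per(\alpha)^g$. The problem is to save
one factor. Hotchkiss and Perry \cite{HP} did so for $g=3$, for all periods, by
developing Donaldson--Thomas theory for twisted derived categories. On a general
nonalgebraic complex torus of dimension at least three the analogue of
\eqref{conjecture:eq} is false \cite{Hotchkiss}, so any proof has to make use of
algebraic cycles. As far as we know, the exponent $g$ has remained the best one
available on a general abelian variety of dimension $g\ge 4$.

We shall obtain the exponent $g-1$ in all dimensions. For an abelian variety $A$
of dimension $g$, denote by $N(A)$ the greatest common divisor of the intersection
numbers $(h_1\cdots h_g)$ of divisor classes $h_1,\dots,h_g$ on $A$.

\begin{theorem} \label{main:thm}
Let $A$ be a complex abelian variety of dimension $g\ge 2$. For every
$\alpha\in\Br(A)$,
\[
\ind(\alpha)\ \big|\ (g-1)!\,N(A)\,\per(\alpha)^{g-1}.
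\]
\end{theorem}

A polarization $h$ of type $(d_1,\dots,d_g)$ has $(h^g)=g!\,d_1\cdots d_g$, and
$N(A)$ divides this number. A prime which does not divide the period does not
divide the index, so the theorem has the following consequence.

\begin{corollary} \label{conjecture:coro}
The period-index conjecture \eqref{conjecture:eq} holds for every class in
$\Br(A)$ whose period is prime to $(g-1)!\,N(A)$. If $A$ is principally polarized,
it holds for every class whose period is prime to $g!$.
\end{corollary}

We do not settle the conjecture at the finitely many primes dividing
$(g-1)!\,N(A)$. At those primes Theorem~\ref{main:thm} gives it only up to a
factor independent of $\alpha$ (see Remark~\ref{primes:remark}). At the other
primes the bound is attained: on a very general polarized abelian variety, the
index is exactly $\per(\alpha)^{g-1}$ for the classes satisfying a simple
genericity condition (Proposition~\ref{exact:prop}).

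The proof rests on two facts. The first comes from noncommutative tori. Elliott
and Li \cite{EL} classified these algebras up to Morita equivalence by using the
$\SO(n,n|\Z)$ action of Rieffel and Schwarz \cite{RS} to replace the algebra of a
skew-symmetric matrix $\theta$ by the product of a simple algebra and an ordinary
torus. When $\theta$ is rational only the ordinary torus is left, and the
equivalence bimodule is a vector bundle on it with a connection of constant
curvature \cite[Theorem 3.1 and Corollary 4.2]{EL} (see also \cite{Rieffel,
Schwarz, Li}). We apply this to the matrix of a Brauer class. The ordinary torus
is then itself an abelian variety, but the curvature need not be of type $(1,1)$,
and so the connection need not define a holomorphic structure. The second fact is
that on a curve every connection does define one. Taking cohomology along a
curve, we get twisted sheaves on $A$ whose Euler characteristic is governed by the
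curvature. This is where the factor is saved.

In the language of algebraic geometry, we compute the rank of a twisted
Fourier--Mukai transform of a line bundle on a curve. The transforms in question
are those of Polishchuk \cite{Polishchuk}, built from Mukai's semi-homogeneous
bundles \cite{Mukai}. The vanishing of Brauer classes on curves is also the
starting point of \cite{HM}, and Fourier--Mukai transforms and curves both enter
the argument of \cite{HP}. The construction below is direct and uses neither
derived categories nor deformation theory.

Section~\ref{preliminaries:sec} collects what we need about twisted sheaves and
about curves on the dual abelian variety. In Section~\ref{curves:sec} we restrict
the Morita equivalence to curves and bound the index by an intersection number.
Theorem~\ref{main:thm} is deduced in Section~\ref{index:sec}, where we also show
that it is sharp. Section~\ref{fields:sec} treats other ground fields.

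\section{Preliminaries} \label{preliminaries:sec}

Until Section~\ref{fields:sec}, $A=V/H$ is a complex abelian variety of dimension
$g\ge 2$, where $H$ is a lattice in the complex vector space $V$. We identify
$H^2(A,\Q)$ with the space of rational alternating forms on $H$, and view these as
constant $2$-forms on $A$. The N\'eron--Severi group $\NS(A)$ consists of the
integral forms of type $(1,1)$. General facts on abelian varieties can be found in
\cite{BL}. We write $e(t)=e^{2\pi it}$.

\subsection{Twisted sheaves} \label{twisted:subsec}

Let $\theta$ be a rational alternating form on a lattice $\Gamma$. By a
\emph{$\theta$-representation} of $\Gamma$ we mean a map $\rho$ from $\Gamma$ to the
unitary matrices of some size such that
\[
\rho(\gamma)\rho(\gamma')=e(\theta(\gamma,\gamma')/2)\,\rho(\gamma+\gamma').
\]
If $(\gamma_j)$ is a basis of $\Gamma$ and the unitary matrices $M_j$ satisfy
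$M_jM_l=e(\theta(\gamma_j,\gamma_l))M_lM_j$, then there is a $\theta$-representation
with $\rho(\gamma_j)=M_j$, namely
\[
\rho\Big(\sum_j k_j\gamma_j\Big)
=e\Big(-\frac12\sum_{j<l}k_jk_l\,\theta(\gamma_j,\gamma_l)\Big)M_1^{k_1}M_2^{k_2}\cdots.
\]

Now let $\theta\in H^2(A,\Q)$. A \emph{$\theta$-twisted sheaf} is a coherent
analytic sheaf on $V$ together with lifts $U_\gamma$ of the translations by
$\gamma\in H$ such that
\begin{equation} \label{twisted:eq}
U_\gamma U_{\gamma'}=e(\theta(\gamma,\gamma')/2)\,U_{\gamma+\gamma'}.
\end{equation}
A $\theta$-representation of $H$ on $\C^r$ (one is written down in
Lemma~\ref{matrices:lemma}) makes $E=\cO_V\otimes\C^r$ a $\theta$-twisted vector
bundle. Conjugation by the $U_\gamma$ is an action of $H$ on
$\mathcal{E}nd(E)$. Hence $\mathcal{E}nd(E)$ descends to an Azumaya algebra $\cA$ of
degree $r$ on $A$, which is algebraic by GAGA. Denote its class in $\Br(A)$ by
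$\alpha_\theta$.

Up to a sign fixed by conventions, $\alpha_\theta$ is the image of $\theta$ under
\[
H^2(A,\Q)\longrightarrow H^2(A,\Q/\Z)\longrightarrow \Br(A).
\]
By the Kummer sequence this homomorphism is surjective, and its kernel is
$H^2(A,\Z)+\NS(A)\otimes\Q$ (see \cite{EN}). Consequently:
\begin{enumerate}
\item[(a)] every $\alpha\in\Br(A)$ with $n\alpha=0$ is of the form $\alpha_{B/n}$ with
$B\in H^2(A,\Z)$;
\item[(b)] $\alpha_{(B+h)/n}=\alpha_{B/n}$ for all $h\in\NS(A)$.
\end{enumerate}

The next lemma is standard (cf.\ \cite{Lieblich}).

\begin{lemma} \label{rank:lemma}
The index of $\alpha_\theta$ divides the rank of every $\theta$-twisted sheaf. It is
the greatest common divisor of the ranks of the $\theta$-twisted vector bundles.
\end{lemma}
\begin{proof}
If $\cF$ is $\theta$-twisted, then $\mathcal{H}om(E,\cF)$ descends to a right
$\cA$-module on $A$. By Morita theory and GAGA, this is an equivalence from the
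$\theta$-twisted sheaves to the coherent algebraic right $\cA$-modules. It
multiplies ranks by $r$, and it matches vector bundles with vector bundles.

Set $\iota=\ind(\alpha_\theta)$. The generic fiber of $\cA$ is $M_s(D)$, where $D$ is a
division algebra of degree $\iota$ and $r=s\iota$. Its simple module has dimension
$s\iota^2=r\iota$ over $\C(A)$. Hence $\iota$ divides the rank of every
$\theta$-twisted sheaf. The simple module is the generic fiber of a coherent
$\cA$-module. As $A$ is smooth and projective, that module has a finite resolution by
$\cA$-modules which are locally free over $\cO_A$. Thus $\iota$ is an alternating sum
of ranks of $\theta$-twisted vector bundles.
\end{proof}

\subsection{Curves on the dual abelian variety} \label{dual:subsec}

Denote by $\hat V$ the complex vector space of antilinear maps $V\to\C$, and set
$\langle z,v\rangle=\operatorname{Im}z(v)$ for $z\in\hat V$ and $v\in V$. This is a
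perfect real pairing. Let $H'\subseteq H$ be a subgroup of finite index, and set
\[
\Gamma=\{y\in\hat V:\langle y,H'\rangle\subseteq\Z\},\qquad T=\hat V/\Gamma.
\]
Then $T$ is the dual of the abelian variety $A'=V/H'$, and
\begin{equation} \label{duality:eq}
H^k(A',\Z)=\textstyle\bigwedge^k\Gamma=H_k(T,\Z).
\end{equation}

\begin{lemma} \label{cycle:lemma}
For every $h'\in\NS(A')$, the element $(g-1)!\,h'$ of $H_2(T,\Z)$ is the class of an
algebraic $1$-cycle on $T$.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the Poincar\'e bundle on $A'\times T$. The Fourier transform
$\mathsf F(x)=\pr_{2*}(\pr_1^*x\cdot\ch\mathcal P)$ maps $H^k(A',\Z)$ onto
$H^{2g-k}(T,\Z)$. On $H^k$ it agrees, up to sign, with \eqref{duality:eq} followed by
Poincar\'e duality \cite[Proposition 1]{Beauville}.

Take a line bundle $L$ of class $h'$, and let $\xi$ be the class of
$R\pr_{2*}(\pr_1^*L\otimes\mathcal P)$ in the Grothendieck group of $T$. By the
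Grothendieck--Riemann--Roch theorem $\ch\xi=\mathsf F(\exp h')$, and so
$\ch_{g-1}\xi=\mathsf F(h')$. By Newton's formulas, $(g-1)!\,\ch_{g-1}\xi$ is a
polynomial with integer coefficients in the Chern classes of $\xi$. It is therefore
the class of an algebraic cycle.
\end{proof}

\section{Morita equivalence along curves} \label{curves:sec}

Our goal in this section is a bound for the index in terms of any one integral
lift of the class.

\begin{theorem} \label{intersection:thm}
Let $B\in H^2(A,\Z)$, let $n\ge 1$, and let $h\in\NS(A)$. Then
\[
\ind(\alpha_{B/n})\ \big|\ n^{g-1}\,(B^{g-1}\cdot h).
\]
\end{theorem}

\begin{remark} \label{pfaffian:remark}
Up to sign, the integer $(B^{g-1}\cdot h)$ is $(g-1)!$ times the derivative at $u=0$
of the Pfaffian $\Pf(B+uh)$. Thus \eqref{conjecture:eq} holds for a class of period
$n$ prime to $(g-1)!$ as soon as the Pfaffian of one lift $B$ has, in the direction
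of one divisor class, a derivative prime to $n$. No condition on the degree of a
polarization is involved here.
\end{remark}

Fix $\theta\in H^2(A,\Q)$. By the elementary divisor theorem for alternating forms,
$H$ has a basis $\lambda_1,\mu_1,\dots,\lambda_g,\mu_g$ such that the planes
$\Z\lambda_j\oplus\Z\mu_j$ are mutually orthogonal for $\theta$. Fix any such basis,
and write
\[
\theta(\lambda_j,\mu_j)=a_j/m_j,\qquad m_j\ge 1,\quad \gcd(a_j,m_j)=1.
\]
Choose integers $a_j'$ with $a_ja_j'\equiv 1\pmod{m_j}$, and set
\[
r=m_1\cdots m_g,\qquad H'=\bigoplus_j m_j(\Z\lambda_j\oplus\Z\mu_j).
\]
Let $\Gamma$ and $T$ be associated to $H'$ as in Subsection~\ref{dual:subsec}. Denote
by $\xi_1,\eta_1,\dots,\xi_g,\eta_g$ the basis of $\Gamma$ dual to
$m_1\lambda_1,m_1\mu_1,\dots,m_g\lambda_g,m_g\mu_g$. Let $\theta'$ be the alternating
form on $\Gamma$ for which the planes $\Z\xi_j\oplus\Z\eta_j$ are mutually orthogonal
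and
\[
\theta'(\xi_j,\eta_j)=a_j'/m_j.
\]
We view $\theta'$ as a constant $2$-form on $T$. The form $r\theta'$ is integral.

Theorem~\ref{intersection:thm} will be obtained by applying the following
proposition to the cycles of Lemma~\ref{cycle:lemma}.

\begin{proposition} \label{curve:prop}
The index of $\alpha_\theta$ divides $r$. It also divides $r\int_Z\theta'$ for every
algebraic $1$-cycle $Z$ on $T$.
\end{proposition}

\begin{example} \label{jacobian:example}
Let $A$ be the Jacobian of a curve $C$, and let $(\lambda_j,\mu_j)$ be a symplectic
basis for the principal polarization. Take $m_1=\dots=m_g=n$. Then $r=n^g$ and
$T\cong A$, and the curve $C\subseteq T$ has class $\pm\sum_j\xi_j\wedge\eta_j$. Hence
\[
r\int_C\theta'=\pm\, n^{g-1}(a_1'+\dots+a_g').
\]
If $a_1'+\dots+a_g'$ is prime to $n$, the proposition gives
$\ind(\alpha_\theta)\mid n^{g-1}$. Here $n$ may have small prime factors.
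\end{example}

For the proof of Proposition~\ref{curve:prop} we first construct the equivalence
bimodule explicitly.

\begin{lemma} \label{matrices:lemma}
There are a $\theta$-representation $\rho$ of $H$ and a $\theta'$-representation
$\rho'$ of $\Gamma$, both on $\C^r$, such that
\begin{equation} \label{mixed:eq}
\rho'(y)\rho(\gamma)=e(\langle y,\gamma\rangle)\,\rho(\gamma)\rho'(y)
\qquad (y\in\Gamma,\ \gamma\in H).
\end{equation}
\end{lemma}
\begin{proof}
Write $\C^r=\bigotimes_j\C^{m_j}$. Let $X_j$ and $Y_j$ be the clock and shift
matrices on the $j$-th factor, so that $X_jY_j=e(1/m_j)Y_jX_j$. Set
\[
\rho(\lambda_j)=X_j^{a_j},\qquad \rho(\mu_j)=Y_j,\qquad
\rho'(\xi_j)=Y_j^{-a_j'},\qquad \rho'(\eta_j)=X_j.
\]
We have
\[
X_j^{a_j}Y_j=e(a_j/m_j)\,Y_jX_j^{a_j},\qquad
Y_j^{-a_j'}X_j=e(a_j'/m_j)\,X_jY_j^{-a_j'}.
\]
So $\rho$ and $\rho'$ extend to representations of the required kinds, as in
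Subsection~\ref{twisted:subsec}. It suffices to check \eqref{mixed:eq} on basis
elements. The only nonzero pairings are
$\langle\xi_j,\lambda_j\rangle=\langle\eta_j,\mu_j\rangle=1/m_j$. For these,
\eqref{mixed:eq} reads $Y_j^{-a_j'}X_j^{a_j}=e(1/m_j)X_j^{a_j}Y_j^{-a_j'}$ and
$X_jY_j=e(1/m_j)Y_jX_j$, and both hold. The remaining pairs of matrices commute.
\end{proof}

\begin{lemma} \label{bundle:lemma}
There are a smooth complex vector bundle $W$ of rank $r$ on $T$, a connection
$\nabla$ on $W$, and bundle automorphisms $R_\gamma$ of $W$, for $\gamma\in H$, such
that:
\begin{enumerate}
\item $c_1(W)=-r\theta'$;
\item $R_\gamma R_{\gamma'}=e(\theta(\gamma,\gamma')/2)\,R_{\gamma+\gamma'}$;
\item $\nabla_uR_\gamma=R_\gamma(\nabla_u+2\pi i\langle u,\gamma\rangle)$ for every
constant vector field $u\in\hat V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W$ be the bundle whose sections are the smooth maps $s:\hat V\to\C^r$ with
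\begin{equation} \label{section:eq}
s(z+y)=e(\theta'(z,y)/2)\,\rho'(y)s(z)\qquad (y\in\Gamma).
\end{equation}
These conditions are consistent, because
\[
e(\theta'(z+y',y)/2)\,e(\theta'(z,y')/2)\,\rho'(y)\rho'(y')
=e(\theta'(z,y+y')/2)\,\rho'(y+y').
\]
Define
\begin{align*}
(\nabla_us)(z)&=(\partial_us)(z)+\pi i\,\theta'(z,u)\,s(z),\\
(R_\gamma s)(z)&=e(\langle z,\gamma\rangle)\,\rho(\gamma)s(z).
\end{align*}
Differentiating \eqref{section:eq} and using $\theta'(u,y)+\theta'(y,u)=0$, we see that
$\nabla_us$ satisfies \eqref{section:eq}. By \eqref{mixed:eq}, so does $R_\gamma s$.
The curvature is $[\nabla_u,\nabla_w]=2\pi i\,\theta'(u,w)$, which gives (1).
Statements (2) and (3) are immediate from the formulas.
\end{proof}

\begin{remark} \label{Morita:remark}
By (2), the smooth noncommutative torus with matrix $\theta$ acts on the sections of
$W$. The torus $T$ is the spectrum of its center, and $(W,\nabla)$ is a complete
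Morita equivalence between it and $C^\infty(T)$ of the kind given by
\cite[Corollary 4.2]{EL}. An element of $\SO(2g,2g|\Z)$ carrying $\theta$ to $0$, as in
\cite[Proposition 3.3]{EL}, is the direct sum of the matrices
\[
\begin{pmatrix} m_jI & -a_jJ\\ -a_j'J & -k_jI\end{pmatrix},\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad a_ja_j'-m_jk_j=1.
\]
The curvature is read off from the first block column.
\end{remark}

Proposition~\ref{curve:prop} can now be proved.

\begin{proof}[Proof of Proposition~\ref{curve:prop}]
The first assertion follows from Lemmas~\ref{rank:lemma} and \ref{matrices:lemma}. For
the second, we may normalize the components of $Z$. So it is enough to show that
$\ind(\alpha_\theta)$ divides $r\int_Cf^*\theta'$ whenever $C$ is a compact connected
Riemann surface and $f:C\to T$ is holomorphic.

For $v\in V$, define a constant $1$-form $\beta_v$ on $T$ by
$\beta_v(u)=\pi\,\overline{u(v)}$ for $u\in\hat V$. It is of type $(0,1)$, and it depends
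complex linearly on $v$. Since
\[
2\pi i\langle u,\gamma\rangle=\pi u(\gamma)-\pi\overline{u(\gamma)},
\]
the $(0,1)$-part of Lemma~\ref{bundle:lemma}(3) says that
$\nabla^{0,1}R_\gamma=R_\gamma(\nabla^{0,1}-\beta_\gamma)$. Therefore
\begin{equation} \label{intertwine:eq}
(\nabla^{0,1}+\beta_{v+\gamma})R_\gamma=R_\gamma(\nabla^{0,1}+\beta_v)
\qquad (v\in V,\ \gamma\in H).
\end{equation}

Let $\cE$ be the pull-back of $f^*W$ to $V\times C$, and equip it with the operator
\[
D=\bar\partial_V+f^*\nabla^{0,1}+f^*\beta_v,
\]
where $v$ is the coordinate on $V$. We claim that $D^2=0$. The component of $D^2$
along $V$ is $\bar\partial_V^2=0$. The mixed component is $\bar\partial_V(f^*\beta_v)$,
which vanishes because $\beta_v$ is holomorphic in $v$. The component along $C$
vanishes because a curve carries no forms of type $(0,2)$. By the Koszul--Malgrange
theorem, $D$ makes $\cE$ a holomorphic vector bundle.

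For $\gamma\in H$, let $U_\gamma$ send the fiber of $\cE$ at $(v,x)$ to the fiber at
$(v+\gamma,x)$ by means of $R_\gamma$. By \eqref{intertwine:eq} each $U_\gamma$ is
holomorphic, and by Lemma~\ref{bundle:lemma}(2) the $U_\gamma$ satisfy
\eqref{twisted:eq}. The projection $q:V\times C\to V$ is proper. By Grauert's theorem
the sheaves $\cF_i=R^iq_*\cE$, $i=0,1$, are coherent, and the $U_\gamma$ make them
$\theta$-twisted sheaves.

The rank of $\cF_i$ is the dimension of $H^i(C,\cE|_{\{v\}\times C})$ for general $v$. The
Riemann--Roch theorem and Lemma~\ref{bundle:lemma}(1) give
\[
\rank\cF_0-\rank\cF_1=-r\int_Cf^*\theta'+r(1-\operatorname{genus}C).
\]
By Lemma~\ref{rank:lemma}, $\ind(\alpha_\theta)$ divides the left side. It divides $r$
as well, and hence it divides $r\int_Cf^*\theta'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intersection:thm}]
Set $\theta=B/n$. Choose the basis $(\lambda_j,\mu_j)$ so that the integers
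$b_j=B(\lambda_j,\mu_j)$ satisfy $b_1\mid b_2\mid\dots\mid b_g$ (some of them may be
zero). Set
\[
\delta_j=\gcd(b_j,n),\qquad \delta=\delta_1\cdots\delta_g,\qquad c_j=h(\lambda_j,\mu_j).
\]
Then $m_j=n/\delta_j$ and $a_j=b_j/\delta_j$. Since $m_g$ divides every $m_j$, we have
$H'\subseteq m_gH$. Hence the form
\[
h'=(\delta/n)^2\,h=(\delta_1\cdots\delta_{g-1}/m_g)^2\,h
\]
is integral on $H'$, and so belongs to $\NS(V/H')$. As an element of
$\bigwedge^2\Gamma$, its coefficient at $\xi_j\wedge\eta_j$ is
$h'(m_j\lambda_j,m_j\mu_j)=(\delta/\delta_j)^2c_j$.

By Lemma~\ref{cycle:lemma} there is a $1$-cycle $Z$ on $T$ of class $(g-1)!\,h'$. For
this cycle,
\[
r\int_Z\theta'=(g-1)!\sum_j a_j'\,\frac{r}{m_j}\Big(\frac{\delta}{\delta_j}\Big)^2c_j.
\]
Multiply by $a_1\cdots a_g$, and use $a_ja_j'(r/m_j)\equiv r/m_j\pmod r$ and
$a_lm_l\delta_l^2=nb_l$. We get
\[
a_1\cdots a_g\cdot r\int_Z\theta'\equiv
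n^{g-1}(g-1)!\sum_jc_j\prod_{l\ne j}b_l\pmod r.
\]
The right side is $\pm\,n^{g-1}(B^{g-1}\cdot h)$. By Proposition~\ref{curve:prop},
$\ind(\alpha_\theta)$ divides both $r$ and the left side, and the theorem follows.
\end{proof}

\section{Period and index} \label{index:sec}

In this section we deduce Theorem~\ref{main:thm} by varying the lift $B$, and then
examine how accurate the bound is.

\begin{proof}[Proof of Theorem~\ref{main:thm}]
Set $n=\per(\alpha)$. By (a) of Subsection~\ref{twisted:subsec}, we have
$\alpha=\alpha_{B/n}$ for some $B\in H^2(A,\Z)$. Let $h_1,\dots,h_g\in\NS(A)$. For
$I\subseteq\{1,\dots,g-1\}$ set $B_I=B+\sum_{j\in I}h_j$. By (b),
$\alpha=\alpha_{B_I/n}$ for every $I$. Theorem~\ref{intersection:thm} therefore shows
that $\ind(\alpha)$ divides each of the integers $n^{g-1}(B_I^{g-1}\cdot h_g)$. The
polarization identity gives
\[
\sum_I(-1)^{g-1-|I|}\,(B_I^{g-1}\cdot h_g)=(g-1)!\,(h_1\cdots h_g).
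\]
Hence $\ind(\alpha)$ divides $(g-1)!\,(h_1\cdots h_g)\,n^{g-1}$. It remains to take the
greatest common divisor over all $h_1,\dots,h_g$.
\end{proof}

The bound passes to finite quotients of abelian varieties, for instance to smooth
models of Kummer varieties.

\begin{corollary} \label{quotient:coro}
Let $X$ be a smooth projective variety of dimension $g$ admitting a dominant rational
map $A\dashrightarrow X$ of degree $m$. Then, for every $\alpha\in\Br(X)$,
\[
\ind(\alpha)\ \big|\ m\,(g-1)!\,N(A)\,\per(\alpha)^{g-1}.
\]
\end{corollary}
\begin{proof}
The map is defined outside a subset of codimension at least two. By purity, the
pull-back of $\alpha$ extends to a class $\alpha'\in\Br(A)$, whose period divides that
of $\alpha$. Since $[\C(A):\C(X)]=m$, the index of $\alpha$ divides $m\ind(\alpha')$.
\end{proof}

We turn to lower bounds. The obstruction used below is the Hodge-theoretic one of
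Kresch \cite{Kresch}, developed in \cite{dJP, Hotchkiss}. Its hypothesis on Hodge
classes is satisfied by a very general polarized abelian variety of any type, by a
theorem of Mattuck \cite{Mattuck}.

\begin{proposition} \label{exact:prop}
Let $h$ be a polarization of $A$, and suppose that every rational Hodge class on $A$
is a polynomial in $h$. Let $p$ be a prime not dividing $(h^g)$, and let $n$ be a
power of $p$. Let $B\in H^2(A,\Z)$ be such that the polynomial $\Pf(B+uh)\in\Z[u]$ has
no multiple root in $\overline{\mathbb F}_p$. Then $\alpha_{B/n}$ has period $n$ and
index $n^{g-1}$.
\end{proposition}
\begin{proof}
Set $\theta=B/n$. The period of $\alpha_\theta$ divides $n$, and
Corollary~\ref{conjecture:coro} applies to $\alpha_\theta$. By Lemma~\ref{rank:lemma} it
is therefore enough to show that $n^{g-1}$ divides the rank of every $\theta$-twisted
vector bundle $\cF$.

The scalars in \eqref{twisted:eq} have modulus one, so $\cF$ has a Hermitian metric
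invariant under the $U_\gamma$. Let $\nabla$ be its Chern connection and $\Omega$ the
curvature. The form $\operatorname{tr}\exp(i\Omega/2\pi)$ descends to $A$, and its
cohomology class $w$ is a sum of classes of type $(k,k)$. As in the proof of
Lemma~\ref{bundle:lemma}, the smooth sections of $\cF$ satisfying
$s(v+\gamma)=e(\theta(v,\gamma)/2)\,U_\gamma s(v)$ are the sections of a smooth vector
bundle on $A$. On this bundle $\nabla_u+\pi i\,\theta(v,u)$ is a connection with curvature
$\Omega+2\pi i\theta$. Its Chern character is $w\exp(-\theta)$. Chern characters on a
torus are integral, so
\begin{equation} \label{integral:eq}
w\exp(-\theta)\in H^*(A,\Z).
\end{equation}
In particular $w$ is rational. By hypothesis $w=\sum_{k=0}^gw_kh^k/k!$ with
$w_k\in\Q$, and $w_0=\rank\cF$.

The form $h$ is unimodular on $H\otimes\Z_p$. Define an endomorphism $\Phi$ of
$H\otimes\Z_p$ by $B(x,y)=h(\Phi x,y)$. It is self-adjoint for $h$, and
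$\det(\Phi+u)=(\Pf(B+uh)/\Pf h)^2$. Over the ring of integers $\cO$ of a suitable finite
unramified extension of $\Q_p$, this polynomial equals $\prod_{j=1}^g(u+\nu_j)^2$, with
the $\nu_j$ distinct modulo $p$. Thus $H\otimes\cO$ is the direct sum of the generalized
eigenspaces of $\Phi$. These have rank two and are mutually orthogonal for both $h$ and
$B$. Hence there is a basis $\epsilon_1,\epsilon_1',\dots,\epsilon_g,\epsilon_g'$ of
$H^1(A,\cO)$ such that
\[
h=\sum_jx_j,\qquad B=\sum_j\nu_jx_j,\qquad\text{where } x_j=\epsilon_j\wedge\epsilon_j'.
\]

Let $\ell$ be the linear functional on polynomials in $t$ of degree at most $g$ given
by $\ell(t^k)=w_k$. Set $P_j(t)=\prod_{l\ne j}(t-\nu_l/n)$. The coefficient of
$\prod_{l\ne j}x_l$ in $w\exp(-\theta)$ is $\ell(P_j)$, and so $\ell(P_j)\in\cO$ by
\eqref{integral:eq}. Lagrange interpolation gives
\[
1=\sum_j\frac{P_j(t)}{P_j(\nu_j/n)}
=n^{g-1}\sum_j\frac{P_j(t)}{\prod_{l\ne j}(\nu_j-\nu_l)}.
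\]
The last denominators are units of $\cO$. Applying $\ell$, we obtain
$w_0\in n^{g-1}\cO$, as required.
\end{proof}

\begin{example} \label{exact:example}
Let $(A,h)$ be a very general principally polarized abelian variety, and write
$h=\sum_jx_j$ in a symplectic basis as above. For $B=\sum_j j\,x_j$ we have
$\Pf(B+uh)=\pm\prod_j(u+j)$. So if $n$ is a power of a prime $p>g$, the class
$\alpha_{B/n}$ has period $n$ and index $n^{g-1}$. For such $n$, the largest index of a
class of period $n$ on $A$ is therefore exactly $n^{g-1}$.
\end{example}

\begin{remark} \label{primes:remark}
The constant in Theorem~\ref{main:thm} has two sources. One is that the polynomial in
Remark~\ref{pfaffian:remark} may have a derivative divisible by $p$ for every lift $B$,
when $p$ is small or divides the degree of every polarization. The other is the
factorial in Lemma~\ref{cycle:lemma}. That factor cannot simply be dropped: on a very
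general principally polarized abelian variety of dimension at least four, every curve
class is an even multiple of the minimal class \cite{EGS}. We do not know whether the
constant is needed in Theorem~\ref{main:thm}. For $g\le 3$ it is not, by \cite{dJ, HP}.
\end{remark}

\section{Abelian varieties over other fields} \label{fields:sec}

We conclude by transferring the bound to arbitrary algebraically closed fields. Only one
polarization can be lifted from positive characteristic in general, so $N(A)$ is
replaced by a self-intersection number.

\begin{theorem} \label{fields:thm}
Let $A$ be an abelian variety of dimension $g\ge 2$ over an algebraically closed field
$k$, and let $L$ be an ample line bundle on $A$. If $\alpha\in\Br(A)$ and $n\alpha=0$,
with $n$ invertible in $k$, then
\[
\ind(\alpha)\ \big|\ (g-1)!\,(L^g)\,n^{g-1}.
\]
In particular, \eqref{conjecture:eq} holds for $\alpha$ if its period is prime to
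$(L^g)$ and to the characteristic.
\end{theorem}
\begin{proof}
Suppose first that $k$ has characteristic zero. The data $A$, $L$, $\alpha$, and the
relation $n\alpha=0$, are defined over a countable algebraically closed subfield of $k$,
which embeds in $\C$. The index does not change under an extension of algebraically
closed ground fields, so Theorem~\ref{main:thm} applies.

Now let $k$ have positive characteristic. Every polarized abelian variety lifts to
characteristic zero \cite{NO}. More precisely, there are a complete discrete valuation
ring $S$, with residue field $k$ and with fraction field $K$ of characteristic zero, and
a polarized abelian scheme $\mathcal X$ over $S$ whose special fiber is $A$ with the
polarization defined by $L$. The polarization of $\mathcal X_{\overline K}$ has the same
degree, and so comes from an ample line bundle with self-intersection number $(L^g)$.

By the Kummer sequence $\alpha$ comes from $H^2(A,\mu_n)$, and this group equals
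$H^2(\mathcal X,\mu_n)$ by proper base change. Thus $\alpha$ is the restriction of a class
$\tilde\alpha\in H^2(\mathcal X,\mathbb G_m)$ with $n\tilde\alpha=0$. By the first case, the
index of $\tilde\alpha$ over $\overline K(\mathcal X)$ divides $(g-1)!\,(L^g)\,n^{g-1}$.
After replacing $K$ by a finite extension, and $S$ by its integral closure there, we may
assume that the same is true over $K(\mathcal X)$.

The local ring of $\mathcal X$ at the generic point of $A$ is a discrete valuation ring
with fraction field $K(\mathcal X)$ and residue field $k(A)$. The index of a Brauer class
of such a ring over the residue field equals its index over the completed fraction field,
and therefore divides its index over the fraction field. This proves the first assertion.
The second follows because $g!$ divides $(L^g)$.
\end{proof}

\end{document}
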